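\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Cohomology of open elliptic manifolds]
{On the Cohomology of Open Quasiregularly Elliptic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if an oriented Riemannian $4$-manifold, compact or not, receives a nonconstant $K$-quasiregular mapping from $\R^4$, then the dimension of its real cohomology is bounded in terms of $K$ alone. In dimension $n$ we obtain such a bound in degree $n-2$, and a sharp bound for the classes of finite conformal energy in the degrees $1,\dots,n-1$. The proofs rest on value distribution estimates for the counting function, applied on covering spaces of a neighborhood of infinity.
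\end{abstract}

\maketitle

\section*{Introduction}

Picard's theorem can be read as a statement about topology. A Riemann surface which receives a nonconstant holomorphic mapping from the plane is the sphere, the plane, the punctured plane or a torus, so its first Betti number is at most two. A single bound limits both punctures and handles, and compactness plays no role. The theories of R.~Nevanlinna and L.~Ahlfors trace this fact to the even distribution of the preimages of points.

In higher dimensions the place of holomorphic functions is taken by the quasiregular mappings of Yu.~G.~Reshetnyak. A connected oriented Riemannian $n$-manifold $N$ is called \emph{$K$-quasiregularly elliptic} if there is a nonconstant $K$-quasiregular mapping $\R^n\to N$. Here punctures and handles have been treated separately. S.~Rickman \cite{R80} bounded the number of omitted values in terms of $n$ and $K$, and I.~Holopainen and S.~Rickman \cite{HR1,HR2} bounded the number of ends of $N$. The dependence on $K$ is necessary for $n\ge3$ by the constructions of Rickman \cite{R85} and of D.~Drasin and P.~Pankka \cite{DP}. For closed $N$, M.~Bonk and J.~Heinonen \cite{BH} bounded the Betti numbers $b_k(N)$ in terms of $n$ and $K$. E.~Prywes \cite{Pr} improved this to $b_k(N)\le\binom nk$, and S.~Heikkil\"a and P.~Pankka \cite{HP} embedded the cohomology algebra into $\bigwedge^*\R^n$.

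The two lines of results lead to one question: \emph{does the inequality
\begin{equation}\label{question}
b_k(N)\le C(n,K)
\end{equation}
hold for all $K$-quasiregularly elliptic $n$-manifolds, compact or not?} The dependence of $b_k(N)$ on the distortion for open $N$ is recorded as unknown in \cite[Section~1]{HP}. P.~Pankka and K.~Rajala \cite[Theorem~1.3]{PR} proved that every finitely generated subgroup of $\pi_1(N)$ has polynomial growth of order at most $n$, whence $b_1(N)\le n$. Together with the bound for the ends and Poincar\'e duality this gives \eqref{question} for $k=n-1$, and so for all $k$ when $n\le3$. For $2\le k\le n-2$ we know of no earlier general result, not even the finiteness of $b_k(N)$. Other work on open manifolds can be found in \cite{PRW,MP}.

We answer the question in dimension four, the first open case. Our starting point is Rickman's value distribution theory \cite{Rbook}, in the form which I.~Markina and S.~Vodopyanov \cite{MV} gave it in order to reach Carnot groups, where the target has no spherical metric. Its central estimate compares the averages of the counting function over two spheres of the target, with an error that is governed by the module of a ring in the domain and does not grow with the number of preimages \cite[Section~4]{MV}. The estimate is then applied in the small balls of a decomposition, in which liftings are counted \cite[Section~5]{MV}. We use an infinitesimal form of this comparison. It needs no spheres in the target, so it can be applied on a covering space of a neighborhood of infinity. There it limits the number of independent periods of closed $1$-forms.

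Section~1 fixes the terminology. Section~2 contains two inequalities for the counting function, and Section~3 relates this function to its averages. The main work is done in Section~4, where we study closed $1$-forms near infinity. The theorems stated below are proved in Sections~5 and~6.

The methods for closed manifolds do not suffice for the following reason. A class of an open manifold may have only representatives that grow arbitrarily fast, and then their pull-backs admit no useful estimate. The argument of Section~4 never estimates the norm of a form.

Our main result is the following.

\begin{theorem}\label{T1}
There is a constant $C(K)<\infty$ such that every $K$-quasiregularly elliptic $4$-manifold $N$, compact or not, satisfies
$$\dim H^*(N;\R)\le C(K).$$
\end{theorem}

No completeness, bounded geometry or finite topological type is assumed. The dependence on $K$ cannot be removed, even for simply connected manifolds with one end (Remark~\ref{sharp}). Theorem~\ref{T1} comes from a statement valid in all dimensions, whose new part is the degree $n-2$.

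\begin{theorem}\label{T2}
If $N$ is a $K$-quasiregularly elliptic $n$-manifold, $n\ge3$, then
$$b_{n-2}(N)+b_{n-1}(N)\le C(n,K).$$
\end{theorem}

As a consequence we get a Picard theorem in which loops are counted as well as points.

\begin{corollary}\label{Cor}
Let $M$ be a closed connected oriented $n$-manifold, $n\ge3$, and let $X\subset M$ be compact. Suppose that $N=M\setminus X$ is connected and is $K$-quasiregularly elliptic in some Riemannian metric.
\begin{itemize}
\item[(a)] If $M=S^n$, then the \v Cech cohomology of $X$ satisfies $\dim\check H^1(X;\R)\le C(n,K)$.
\item[(b)] If $X$ has topological dimension at most one, then $\dim H^*(N;\R)\le C(n,K)$.
\end{itemize}
\end{corollary}

For instance, the complement of the standard Hawaiian earring in $S^n$, $n\ge4$, carries no quasiregularly elliptic metric. It is simply connected and has one end, so the results of \cite{HR2,PR} do not apply to it.

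The last theorem extends the bound of Prywes to open manifolds. We say that a class in $H^k(N;\R)$ has \emph{finite energy} if it contains a smooth form $\alpha$ with $\int_N|\alpha|^{n/k}<\infty$.

\begin{theorem}\label{T3}
Let $N$ be a quasiregularly elliptic $n$-manifold, $n\ge3$, and let $1\le k\le n-1$. The classes of finite energy form a subspace of $H^k(N;\R)$ of dimension at most $\binom nk$.
\end{theorem}

Equality holds for the torus. We do not decide \eqref{question} for $n\ge5$ and $2\le k\le n-3$. In these degrees we prove only Theorem~\ref{T3} and Corollary~\ref{Cor}(b).

\section{Notations and definitions}

Throughout, $n\ge3$ and $N$ is a smooth connected oriented Riemannian $n$-manifold without boundary. A subset of a manifold is called \emph{bounded} if its closure is compact. If $N$ is noncompact and $P\subset N$ is compact, then $N\setminus P$ has an unbounded component, and the union of $P$ with the bounded components of $N\setminus P$ is compact. We write $H^k(N)$ and $H^k_c(N)$ for the de Rham cohomology and its compactly supported version. Poincar\'e duality identifies $H^k(N)$ with the dual space of $H_c^{n-k}(N)$.

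Open balls in $\R^n$ are denoted by $B(x,r)$, and $B_r=B(0,r)$. If $B=B(x,r)$, then $tB=B(x,tr)$. The letter $c_n$ stands for positive constants depending only on $n$, and $C$ for those depending only on $n$ and $K$. They may change from line to line.

\begin{definition}
Let $\Omega\subset\R^n$ be a domain. A continuous mapping $f:\Omega\to N$ of class $W^{1,n}_{\loc}$ is \emph{$K$-quasiregular} if
$$|Df|^n\le KJ_f\quad\text{and}\quad J_f\le K\ell(Df)^n\quad\text{almost everywhere},$$
where $\ell(Df)=\min_{|\xi|=1}|Df\,\xi|$.
\end{definition}

The first inequality implies the second with $K^{n-1}$ in place of $K$, so the convention does not affect our results. All quasiregular mappings below are nonconstant. We recall their standard properties; see \cite[Chapters~I,~II]{Rbook}, \cite[Chapter~14]{HKM} and, for manifolds, \cite{Ka}.

The mapping $f$ is discrete, open and sense-preserving. Images and preimages of null sets are null, the branch set is null, and $J_f>0$ almost everywhere. With $i(x,f)$ the local index, put
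$$f_*h(y)=\sum_{x\in f^{-1}(y)}i(x,f)h(x),\qquad \nu(Y,y)=f_*\chi_Y(y),\qquad M(Y)=\sup_{y\in N}\nu(Y,y).$$
We call $\nu$ the \emph{counting function}. If $h$ is continuous with compact support, then so is $f_*h$. For a ball $B\Subset\Omega$ the function $\nu(\overline B,\cdot)$ is upper semicontinuous, and it is locally constant outside $f(\partial B)$. The change of variables formula reads $\int_\Omega hJ_f=\int_Nf_*h$. It gives
\begin{equation}\label{cov}
\int_Y(\gamma\circ f)^n|Df|^n\le K\int_N\nu(Y,y)\gamma(y)^n\,dy
\end{equation}
for Borel sets $Y$ and Borel functions $\gamma\ge0$. If $u\in W^{1,n}_{\loc}(N)$ is continuous, then $u\circ f\in W^{1,n}_{\loc}$ and $|\nabla(u\circ f)|\le(|\nabla u|\circ f)|Df|$. For a smooth form $\alpha$ we have $df^*\alpha=f^*d\alpha$ weakly.

\begin{lemma}\label{cross}
Let $B\Subset\Omega$ be a ball. An unbounded connected set $\Gamma\subset N$ which meets $f(B)$ also meets $f(\partial B)$.
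\end{lemma}

\begin{proof}
The set $f(B)$ is open and bounded, and its boundary lies in $f(\partial B)$.
\end{proof}

For a countable family $u=(u_h)$ of functions we put
$$\|u\|=\Big(\sum_h|u_h|^n\Big)^{1/n},\qquad \osc_Yu=\sup_{x,x'\in Y}\|u(x)-u(x')\|.$$
The next statement is the oscillation lemma of F.~W.~Gehring \cite{Ge}.

\begin{lemma}\label{sphere}
Let $u_h\in W^{1,n}_{\loc}(\Omega)$ be continuous, let $\sum_h|\nabla u_h|^n\le\omega^n$ almost everywhere, and let $x_0\in\R^n$. For almost every $r$ we have
\begin{equation}\label{cap}
\big(\osc_\Sigma u\big)^n\le c_n\diam(\Sigma)\int_\Sigma\omega^n\,d\mathcal H^{n-1}
\end{equation}
whenever $\Sigma\subset\Omega$ is the sphere $\partial B(x_0,r)$ or a closed cap in one of its hemispheres. If $\Omega$ contains the ring $Y=\{r_1<|x-x_0|<r_2\}$, then for some $r\in(r_1,r_2)$
\begin{equation}\label{ring}
\Big(\osc_{\partial B(x_0,r)}u\Big)^n\le c_n\Big(\log\frac{r_2}{r_1}\Big)^{-1}\int_Y\omega^n.
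\end{equation}
\end{lemma}

\begin{proof}
On almost every sphere all $u_h$ are locally of class $W^{1,n}$. Morrey's inequality in dimension $n-1$, summed over $h$, gives \eqref{cap}. Dividing by $r$ and integrating, we get \eqref{ring}.
\end{proof}

\section{Main inequalities for the counting function}

Let $f:\Omega\to N$ be $K$-quasiregular. For a Lipschitz function $\varphi\ge0$ with compact support in $\Omega$ we define
$$w_\varphi=\big(f_*\varphi^n\big)^{1/n},\qquad \gamma_\varphi=\big(f_*\big(|\nabla\varphi|^n\ell(Df)^{-n}\big)\big)^{1/n}.$$
Thus $w_\varphi^n$ is a smoothed counting function. The following lemma is our form of the comparison inequality of \cite[Section~4]{MV} and \cite[Chapter~IV]{Rbook}. Closely related estimates appear in \cite{MR}, \cite[Chapter~14]{HKM} and \cite{So}. The point is that the bound does not involve the multiplicity of $f$.

\begin{lemma}\label{energy}
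The function $w_\varphi$ is continuous, has compact support and belongs to $W^{1,n}(N)$. Moreover,
$$|\nabla w_\varphi|\le\gamma_\varphi\quad\text{almost everywhere},\qquad \int_N\gamma_\varphi^n\le K\int_\Omega|\nabla\varphi|^n.$$
\end{lemma}

\begin{proof}
The last inequality follows by a change of variables. For almost every $y$ put $\xi(y)=\sum_{x\in f^{-1}(y)}d(\varphi^n)(x)\circ Df(x)^{-1}$. By H\"older's inequality for sums, $|\xi|\le nw_\varphi^{n-1}\gamma_\varphi$. For every smooth compactly supported $(n-1)$-form $\tau$ on $N$,
$$\int_Nw_\varphi^n\,d\tau=\int_\Omega\varphi^n\,df^*\tau=-\int_\Omega d(\varphi^n)\wedge f^*\tau=-\int_N\xi\wedge\tau.$$
Hence $d(w_\varphi^n)=\xi$ weakly, and $|\nabla(w_\varphi^n+\varepsilon)^{1/n}|\le\gamma_\varphi$ for $\varepsilon>0$. It remains to let $\varepsilon\to0$.
\end{proof}

The \emph{standard cutoff} of a ball $B=B(x_0,r)$ is the function
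$$\psi(x)=\min\{1,(3-|x-x_0|/r)_+\}.$$
It equals $1$ on $2B$ and vanishes outside $3B$, and $\int|\nabla\psi|^n=c_n$. The next lemma plays the role of the first main theorem.

\begin{lemma}\label{fmt}
Let $B=B(x_0,r)$, $3B\Subset\Omega$, and let $\psi$ be the standard cutoff of $B$. Suppose that each sphere $\partial B(x_0,s)$, $r<s<2r$, contains a point $x$ with $w_\psi(f(x))\le t$. Then $M(B)\le C_1t^n$, where $C_1=C_1(n,K)$.
\end{lemma}

\begin{proof}
Write $w=w_\psi$. We have $\nu(2B,\cdot)\le w^n$, and in particular $w\ge1$ on $f(2B)$. By \eqref{cov} and Lemma~\ref{energy},
$$\int_{2B}|\nabla\log(w\circ f)|^n\le K\int_{f(2B)}\frac{\nu(2B,y)}{w(y)^n}\,\gamma_\psi(y)^n\,dy\le c_nK^2.$$
By \eqref{ring} there is a concentric ball $B'$, strictly between $B$ and $2B$, on whose boundary $\log(w\circ f)$ oscillates by at most $C$. Hence $\nu(\overline{B'},\cdot)\le w^n\le Ct^n$ on $f(\partial B')$.

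Let $O$ be a component of $N\setminus f(\partial B')$. On $O$ the function $\nu(\overline{B'},\cdot)$ is constant and does not exceed the continuous function $w^n$. Since $O$ has a boundary point in $f(\partial B')$, this constant is at most $Ct^n$.
\end{proof}

\section{Relations between the counting function and its averages}

In this section and the next one, $N$ is noncompact and $f:\R^n\to N$ is $K$-quasiregular. Given a bounded domain $D\subset N$ of volume $|D|$, we put
$$\av w=\Big(\frac1{|D|}\int_Dw^n\Big)^{1/n}\quad(w\ge0),\qquad \mu(Y)=\frac1{|D|}\int_D\nu(Y,y)\,dy.$$
Then $\mu$ is a Radon measure on $\R^n$, and $\av{w_\varphi}^n=\int\varphi^n\,d\mu$.

\begin{lemma}\label{compare}
Let $w,w_1,w_2\in W^{1,n}(N)$ be continuous and nonnegative.
\begin{itemize}
\item[(a)] For every bounded open set $D'$ we have $\|w-\av w\|_{L^n(D')}\le c\|\nabla w\|_{L^n(N)}$, where $c$ depends only on $N,D,D'$.
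\item[(b)] There is a bounded open set $D_*\supset\overline D$ such that
$$|w_j-\av{w_j}|\le c_D\|\nabla w_j\|_{L^n(N)}\quad\text{on }\partial D_*,\quad j=1,2,$$
where $c_D$ depends only on $N$ and $D$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Apply the Poincar\'e inequality in a smooth bounded domain containing $D\cup D'$. If $\overline w$ is the mean of $w$ there, then $|\av w-\overline w|\le|D|^{-1/n}\|w-\overline w\|_{L^n(D)}$.

(b) Fix a smooth bounded domain containing $\overline D$ and an outer collar of its boundary. By (a) and Fubini's theorem, on one of the parallel hypersurfaces of the collar the $W^{1,n}$-norm of $w_j-\av{w_j}$ is at most a fixed multiple of $\|\nabla w_j\|_{L^n(N)}$ for both $j$. These hypersurfaces have dimension $n-1$, so the Sobolev embedding applies, with a uniform constant.
\end{proof}

\begin{definition}
A bounded domain $D\subset N$ is \emph{admissible} if $f^{-1}(D)$ is nonempty and has no bounded component.
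\end{definition}

If $D$ is admissible, then
\begin{equation}\label{meets}
B\cap f^{-1}(D)\ne\emptyset\quad\text{implies}\quad\partial B\cap f^{-1}(D)\ne\emptyset\quad\text{for every ball }B.
\end{equation}

\begin{lemma}\label{adm}
If $H^k(N)\ne0$ for some $1\le k\le n-1$, then every compact subset of $N$ lies in an admissible domain.
\end{lemma}

\begin{proof}
Choose a closed $k$-form $\alpha$ and a closed compactly supported $(n-k)$-form $\beta$ with $\int_N\alpha\wedge\beta=1$. Let $D$ be a bounded domain containing the given set, $\supp\beta$ and $f(0)$. Suppose that $V$ is a bounded component of $f^{-1}(D)$. Then $f:V\to D$ is proper, of some degree $d\ge1$. The form $\beta'=\chi_Vf^*\beta\in L^{n/(n-k)}$ is weakly closed and has compact support, and $f^*\alpha\in L^{n/k}_{\loc}$ is weakly closed. Mollifications of $f^*\alpha$ are exact on $\R^n$, so $\int f^*\alpha\wedge\beta'=0$. By a change of variables this integral equals $d$, a contradiction.
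\end{proof}

\begin{lemma}\label{infinite}
If $D$ is admissible, then $\mu(\R^n)=\infty$.
\end{lemma}

\begin{proof}
Suppose that $d=\mu(\R^n)$ is finite. It is positive, since $f^{-1}(D)\ne\emptyset$. Take logarithmic cutoffs $\varphi_j\uparrow1$ with $\int|\nabla\varphi_j|^n\to0$. Then $w_{\varphi_j}^n\uparrow\nu(\R^n,\cdot)$ and $\av{w_{\varphi_j}}^n\to d$. Lemmas~\ref{energy} and~\ref{compare}(a) show that $\nu(\R^n,y)=d$ for almost every $y\in N$.

Let $v\in C_0^\infty(N)$ be equal to $1$ on $D$. By \eqref{cov} we have $\nabla(v\circ f)\in L^n(\R^n)$. By \eqref{ring} there are arbitrarily large $r$ such that $v\circ f$ oscillates by less than $1$ on $\partial B_r$. For these $r$, \eqref{meets} gives $f(\partial B_r)\subset\supp v$. By Lemma~\ref{cross}, $f$ omits every unbounded component of $N\setminus\supp v$. This is impossible, since $\nu(\R^n,\cdot)>0$ almost everywhere.
\end{proof}

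\begin{proposition}\label{norm}
Let $D$ be admissible. After replacing $f$ by $x\mapsto f(x_0+rx)$ with suitable $x_0$ and $r>0$, we may assume that $A=\mu(B_1)$ is as large as we wish and that the following hold.
\begin{itemize}
\item[(i)] $M(B_{10})\le C_2A$, where $C_2=C_2(n,K)$.
\item[(ii)] Let $w=w_\psi$, where $\psi$ is the standard cutoff of $B_{1/2}$, and let $a=\av w$. Then $a^n\ge A$, and there is a bounded open set $D_*\supset\overline D$ with $w\ge3a/4$ on $\partial D_*$.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with Rickman's hunting argument \cite{R80}; see also \cite{BP}. Choose $J=J(n)$ so that, for any ball $B$, the ball $30B$ is covered by $J$ balls with centers in $30B$ and with half the radius of $B$. Fix $A_0>0$ and suppose that $\mu(30B)>2J\mu(B)$ whenever $\mu(B)\ge A_0$. By Lemma~\ref{infinite} there is a ball of measure at least $A_0$. Starting from it, we get a sequence of balls in which the radius is halved and the measure is at least doubled at each step. All of them lie in one bounded set, which is absurd. So we may rescale to have $A\ge A_0$ and $\mu(B_{30})\le2JA$.

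Let $w'=w_{\psi'}$, where $\psi'$ is the standard cutoff of $B_{10}$. Then $A\le a^n\le\av{w'}^n\le2JA$, and the gradients of $w$ and $w'$ have $L^n$-norms at most $C$. If $A_0$ is large in terms of $C$ and $c_D$, Lemma~\ref{compare}(b) provides $D_*$ with
$$w\ge3a/4\quad\text{and}\quad w'\le2(2JA)^{1/n}\quad\text{on }\partial D_*.$$
This proves (ii) and shows that $\partial D_*\subset f(B_2)$.

Let $O$ be an unbounded component of $N\setminus\overline{D_*}$. It has a boundary point in $\partial D_*$, so it meets the open set $f(B_2)$. For $10<s<20$ the connected set $f(\partial B_s)$ meets $O$ by Lemma~\ref{cross}. It meets $D$ by \eqref{meets}, since $\mu(B_1)>0$. Therefore it meets $\partial D_*$, and (i) follows from Lemma~\ref{fmt}.
\end{proof}

The geometry of $N$ has affected only the required size of $A$. It does not enter the constants from now on.

\section{Auxiliary statements for the proof of the main theorem}

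The aim of this section is the following statement.

\begin{theorem}\label{core}
There is $C_0=C_0(n,K)$ with the following property. Let $N$ be a noncompact $K$-quasiregularly elliptic $n$-manifold with $H^k(N)\ne0$ for some $1\le k\le n-1$. Let $X\subset N$ be compact, and let $\eta_1,\dots,\eta_b$, $b\ge0$, be smooth closed $1$-forms on $E=N\setminus X$. Then there is a bounded open set $W\supset X$ such that
\begin{itemize}
\item[(a)] $\partial W$ meets at most $C_0$ components of $E$;
\item[(b)] if $b>C_0$, then a nontrivial linear combination of $\eta_1,\dots,\eta_b$ is exact in a neighborhood of $\partial W$.
\end{itemize}
\end{theorem}

The proof has four steps.
\begin{itemize}
\item[1.] We separate $X$ from infinity by a set $S$ lying in the image of a sphere. Its points have many preimages, and these stay away from $f^{-1}(X)$.
\item[2.] We lift $f$ on a small ball to the covering defined by the forms $\eta_l$. We show that the deck transformations which hardly change the counting function of the lifting span a space of bounded dimension.
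\item[3.] We find a suitable small ball for each point of $S$.
\item[4.] We decompose the sphere into boundedly many caps and add up the local bounds.
\end{itemize}

We fix an admissible domain $D\supset X$ by Lemma~\ref{adm} and normalize $f$ as in Proposition~\ref{norm}.

\subsection{Construction of the separating set}

\begin{lemma}\label{sep}
There is $\rho=\rho(n,K)\in(0,1)$ such that for each $R\in(2,3)$ one can find a bounded open set $W\supset D$ whose boundary $S$ has the following properties:
\begin{itemize}
\item[(i)] $S\subset f(\partial B_R)$;
\item[(ii)] $\nu(B_3,y)\ge2^{-n}A$ for all $y\in S$;
\item[(iii)] $\dist(x,f^{-1}(D))\ge\rho$ for all $x\in B_9\cap f^{-1}(S)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w,a,D_*$ be as in Proposition~\ref{norm}(ii). The set
$$P=\{y\in N:\ \nu(\overline{B_R},y)\ge(a/2)^n\}$$
is compact. Let $U$ be the union of the unbounded components of $N\setminus P$, and put $W=N\setminus\overline U$. Then $W$ is bounded. Since $w^n\le\nu(\overline{B_R},\cdot)$, we have $w<a/2$ on $U$. Hence $U$ misses $\partial D_*$. Its components are unbounded, so it misses $D_*$, and $D\subset D_*\subset W$.

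We have $S\subset\partial U\subset P$, which gives (ii). Each point of $S$ is a limit of points outside $P$, so $\nu(\overline{B_R},\cdot)$ is not constant near it. This gives (i).

To prove (iii), put $v=3a/4$ on $D_*$ and $v=\min\{w,3a/4\}$ outside $D_*$. This function is continuous and of class $W^{1,n}_{\loc}$, with $|\nabla v|\le|\nabla w|$. By \eqref{cov}, Lemma~\ref{energy} and Proposition~\ref{norm},
$$\int_{B_{10}}|\nabla(v\circ f)|^n\le CA\le Ca^n.$$
Let $x\in B_9\cap f^{-1}(S)$ and suppose that $\dist(x,f^{-1}(D))<d<1$. For $d<s<1$ the sphere $\partial B(x,s)$ meets $f^{-1}(D)$ by \eqref{meets}. The open set $f(B(x,s))$ contains a point of $\overline U$, so it meets $U$. By Lemma~\ref{cross} the sphere also meets $f^{-1}(U)$. Thus $v\circ f$ oscillates by at least $a/4$ on each of these spheres. Now \eqref{ring} gives $\log(1/d)\le C$.
\end{proof}

\subsection{Estimates for liftings}\label{lift}

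Write $\eta=(\eta_1,\dots,\eta_b)$. Let $G\subset\R^b$ be the countable additive group generated by the integrals of $\eta$ over loops in $E$, taken with the discrete topology. The germs of primitives of $\eta$ give a covering $\pi:\widehat E\to E$, possibly disconnected, on which $G$ acts by deck transformations, freely and transitively on each fiber. There is a smooth function $\theta:\widehat E\to\R^b$ with
\begin{equation}\label{theta}
d\theta=\pi^*\eta,\qquad\theta(g\cdot p)=\theta(p)+g\quad(g\in G).
\end{equation}
We give $\widehat E$ the lifted metric and orientation.

Let $L\ge6$, and let $B=B(z,r)$ be a ball with $f(\overline{LB})\subset E$. On a slightly larger ball than $LB$, the mapping $f$ has a $K$-quasiregular lifting $F$ into $\widehat E$. Let $\psi$ be the standard cutoff of $2B$, and let
$$\varphi(x)=\min\Big\{1,\Big(\frac{\log(Lr/|x-z|)}{\log(L/2)}\Big)_+\Big\}.$$
Thus $\varphi=1$ on $2B$, $\varphi=0$ outside $LB$, and $\int|\nabla\varphi|^n=c_n(\log(L/2))^{1-n}$. We record the counting function of $F$ on all sheets at once:
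$$\Xi=(\Xi_h)_{h\in G},\qquad\Xi_h(p)=\big(F_*\varphi^n\big)^{1/n}(h\cdot p),\quad p\in\widehat E.$$
On a compact subset of $\widehat E$ only finitely many $\Xi_h$ are not identically zero. We have $\Xi_h(g\cdot p)=\Xi_{h+g}(p)$, so
\begin{equation}\label{iso}
\|\Xi(g\cdot p)-\Xi(g\cdot q)\|=\|\Xi(p)-\Xi(q)\|.
\end{equation}
The $f$-preimages of $\pi(p)$ in $LB$ are divided among the $F$-preimages of the points $h\cdot p$. Together with Lemma~\ref{energy} for $F$, this gives
\begin{equation}\label{Xi}
\|\Xi\|=w_\varphi\circ\pi,\qquad\sum_h|\nabla\Xi_h|^n\le(\gamma_\varphi\circ\pi)^n,
\end{equation}
where $w_\varphi$ and $\gamma_\varphi$ are formed with $f$.

\begin{lemma}\label{rank}
For each $\Lambda_0\ge1$ there is $L=L(n,K,\Lambda_0)\ge6$ such that the following holds in the above setting. Let $p\in\widehat E$, $y=\pi(p)$ and $m=\nu(B,y)>0$, and suppose that
$$\nu(6B,y)\le\Lambda_0m,\qquad\nu(LB,y)\le\Lambda m.$$
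Put $\delta=m^{1/n}/100$. Let $\mathcal S$ be the set of those $s\in G$ for which $p$ and $s\cdot p$ lie in a continuum on which both $\Xi$ and $w_\psi\circ\pi$ oscillate by at most $\delta$. Then
$$\dim\spn_\R\mathcal S\le2^n\Lambda.$$
\end{lemma}

\begin{proof}
We may assume that $\mathcal S$ contains an element $s_0\ne0$. Let $\sigma$ be the corresponding continuum. Put
$$T=\{h\in G:\ h\cdot p\in F(B)\},\qquad|g|_*=\|\Xi(g\cdot p)-\Xi(p)\|.$$
The set $T$ is nonempty, and
\begin{equation}\label{mass}
\sum_{h\in T}\Xi_h(p)^n\ge m=(100\delta)^n,\qquad\|\Xi(p)\|^n\le\Lambda m.
\end{equation}
By \eqref{iso} the function $|\cdot|_*$ is symmetric and subadditive, and $|s|_*\le\delta$ for $s\in\mathcal S$. For all but finitely many $g$ the vectors $\Xi(g\cdot p)$ and $\Xi(p)$ have disjoint supports, and then $|g|_*\ge100\delta$.

\emph{Step 1: a sphere of small oscillation.} Take $h\in T$. The set $\bigcup_{j\ge0}(h+js_0)\cdot\sigma$ is connected and meets $F(B)$. It is unbounded because $G$ has no torsion. By Lemma~\ref{cross},
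\begin{equation}\label{translate}
F(\partial(tB))\ \text{meets a translate of }\sigma\quad\text{for }1\le t\le4.
\end{equation}
So each of these spheres contains a point $x$ with $f(x)\in\pi(\sigma)$, where
$$w_\psi(f(x))\le w_\psi(y)+\delta\le2(\Lambda_0m)^{1/n}.$$
Lemma~\ref{fmt}, applied to $2B$, gives $M(2B)\le2^nC_1\Lambda_0m$. By \eqref{Xi}, \eqref{cov} and Lemma~\ref{energy},
$$\sum_h\int_{2B}|\nabla(\Xi_h\circ F)|^n\le KM(2B)\int_N\gamma_\varphi^n\le C\Lambda_0m\Big(\log\frac L2\Big)^{1-n}.$$
If $L$ is large in terms of $n,K,\Lambda_0$, then \eqref{ring} yields a ball $B'=tB$, $1<t<2$, such that $\Xi$ oscillates by at most $\delta$ on $F(\partial B')$. This fixes $L$.

\emph{Step 2: the set $T$ is small.} We show that
\begin{equation}\label{small}
|h-h'|_*<12\delta\quad\text{for all }h,h'\in T.
\end{equation}
By \eqref{translate} some $h_0\cdot\sigma$ meets $F(\partial B')$. Put $p_0=h_0\cdot p$, and let $\mathcal B$ be the component of the open set $\{q:\|\Xi(q)-\Xi(p_0)\|<3\delta\}$ which contains $p_0$. Then $\mathcal B$ contains the connected set $h_0\cdot\sigma\cup F(\partial B')$.

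Let $h\in T$ and $g=h-h_0\ne0$. The points $p_0$ and $g\cdot p_0=h\cdot p$ lie in the same component of $\widehat E$. Join them by a path $\tau$. For large $j$ and all $q\in\tau$, the vectors $\Xi((jg)\cdot q)$ and $\Xi(p_0)$ have disjoint supports. Since $\|\Xi(p_0)\|\ge100\delta$, the path $(jg)\cdot\tau$ then misses $\mathcal B$. Let $j_0\ge0$ be the largest integer for which $(j_0g)\cdot\tau$ meets $\mathcal B$. Then $((j_0+1)g)\cdot\tau$ meets $g\cdot\mathcal B$, so the set
$$\Gamma=g\cdot\mathcal B\ \cup\bigcup_{j>j_0}(jg)\cdot\tau$$
is connected. It is unbounded and contains the point $h\cdot p\in F(B')$. By Lemma~\ref{cross} it meets $F(\partial B')\subset\mathcal B$. By the choice of $j_0$, this means that $g\cdot\mathcal B$ meets $\mathcal B$. In view of \eqref{iso} we get $|h-h_0|_*<6\delta$, and \eqref{small} follows.

\emph{Step 3: disjoint translates of $T$.} We choose short but separated elements of $G$, in the spirit of Gromov's estimate of the first Betti number under a Ricci curvature bound \cite[Chapter~5]{Gr}. Let $e=\dim\spn_\R\mathcal S$. We construct $g_1,\dots,g_e\in G$ with
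\begin{equation}\label{gi}
|g_i|_*<13\delta,\qquad|g_i-g_l|_*\ge12\delta\quad(l<i).
\end{equation}
Suppose that $g_1,\dots,g_{i-1}$ are chosen, and let $H$ be the subgroup they generate. Take $s\in\mathcal S$ outside the real span of $H$, and put $d_j=\inf\{|g|_*:g\in js+H\}$. Then $d_0=0$ and $d_{j+1}\le d_j+\delta$. The cosets $js+H$ are distinct, so $d_j\ge100\delta$ for large $j$. For the first $j$ with $d_j\ge12\delta$ we have $d_j<13\delta$. Any $g_i\in js+H$ with $|g_i|_*<13\delta$ satisfies \eqref{gi}.

By \eqref{small} and \eqref{gi} the sets $T+g_i$ are pairwise disjoint. By \eqref{mass} and the triangle inequality,
$$\Big(\sum_{h\in T+g_i}\Xi_h(p)^n\Big)^{1/n}=\Big(\sum_{h\in T}\Xi_h(g_i\cdot p)^n\Big)^{1/n}\ge100\delta-|g_i|_*\ge\frac{m^{1/n}}2.$$
Summing the $n$th powers over $i$, we obtain $e\,2^{-n}m\le\|\Xi(p)\|^n\le\Lambda m$.
\end{proof}

\subsection{Choice of the small balls}

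For $0<r<1$ consider the lattice $Z=(r/\sqrt n)\mathbb Z^n$. Every point of $\R^n$ is within distance $r/2$ of $Z$. Fix $J_1=J_1(n)$ such that, for $z\in Z$ and $t\ge1$, the ball $B(z,tr)$ is covered by at most $J_1t^n$ balls $B(z',r)$ with $z'\in Z$ and $|z'-z|\le(t+1)r$. We put
$$\Lambda(t)=J_1t^n2^{t+1},\qquad\Lambda_0=\Lambda(6),\qquad L=L(n,K,\Lambda_0),\qquad\Lambda=\Lambda(L),$$
$$c_*=J_1^{-1}(r/6)^n\,2^{-4/r}.$$
Now we fix $r=r(n,K)$ so small that
\begin{equation}\label{r}
(L+1)r<\rho\quad\text{and}\quad2^{-5/r}C_2<c_*.
\end{equation}
All these numbers depend only on $n$ and $K$.

\begin{lemma}\label{balls}
Let $S$ be as in Lemma~\ref{sep} and let $y\in S$. There is $z\in Z\cap B_5$ such that $B=B(z,r)$ and $m=\nu(B,y)$ satisfy
$$f(\overline{LB})\subset E,\qquad m\ge c_*A,\qquad\nu(6B,y)\le\Lambda_0m,\qquad\nu(LB,y)\le\Lambda m.$$
\end{lemma}

\begin{proof}
Let $z$ maximize $2^{-|z|/r}\nu(B(z,r),y)$ over $Z\cap B_7$. The ball $B_3$ is covered by at most $J_1(3/r)^n$ balls $B(z',r)$ with $z'\in Z\cap B_4$. By Lemma~\ref{sep}(ii) the maximum is at least $c_*A$, and so $m\ge c_*A$. At the points with $|z|\ge5$ the maximized quantity is at most $2^{-5/r}C_2A<c_*A$. Hence $|z|<5$.

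Let $1\le t\le L$. If $z'\in Z$ and $|z'-z|\le(t+1)r$, then $z'\in B_7$, and maximality gives $\nu(B(z',r),y)\le2^{t+1}m$. Therefore $\nu(tB,y)\le\Lambda(t)m$.

Finally, $B$ contains a point of $f^{-1}(y)$. By Lemma~\ref{sep}(iii) and \eqref{r}, the ball $\overline{LB}$ misses $f^{-1}(D)$, which contains $f^{-1}(X)$.
\end{proof}

\subsection{Decomposition of the sphere}

\begin{proof}[Proof of Theorem~\ref{core}]
Let $Z'$ be the set of all $z\in Z\cap B_5$ with $f(\overline{B(z,Lr)})\subset E$. For $z\in Z'$ fix a lifting, and let $\varphi_z,\psi_z,\Xi^z$ be the objects attached to $B(z,r)$ in Subsection~\ref{lift}. The cutoffs are $(1/r)$-Lipschitz and supported in $B_6$. Hence $\gamma_{\varphi_z}$ and $\gamma_{\psi_z}$ do not exceed $\gamma/r$, where
$$\gamma^n=f_*\big(\chi_{B_6}\ell(Df)^{-n}\big),\qquad\int_N\gamma^n\le K|B_6|.$$
By \eqref{cov} and Proposition~\ref{norm}(i), $\int_{B_3}(\gamma\circ f)^n|Df|^n\le CA$. So the radii $R\in(2,3)$ with
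\begin{equation}\label{R}
\int_{\partial B_R}(\gamma\circ f)^n|Df|^n\,d\mathcal H^{n-1}\le CA
\end{equation}
form a set of positive measure.

Consider the maps $w_{\psi_z}\circ f$ and $\Xi^z\circ F'$, where $z\in Z'$ and $F'$ is a lifting of $f$ on a ball in $f^{-1}(E)$ with rational center and radius. There are countably many of them, and Lemma~\ref{sphere} applies to each with $\omega=r^{-1}(\gamma\circ f)|Df|$. Choose $R$ satisfying \eqref{R} for which \eqref{cap} holds on $\partial B_R$ for all these maps. Let $W$ and $S=\partial W$ be given by Lemma~\ref{sep} for this $R$.

Let $0<\varepsilon<\rho/2$. Cover $\partial B_R$ by at most $c_n\varepsilon^{1-n}$ closed caps of diameter at most $\varepsilon$. Let $\Sigma_1,\dots,\Sigma_Q$ be those of them which meet $f^{-1}(S)$, and choose $x_i\in\Sigma_i\cap f^{-1}(S)$. By Lemma~\ref{sep}(iii), $\Sigma_i$ lies in a rational ball contained in $f^{-1}(E)$. Let $F_i$ be a lifting of $f$ on this ball, and put
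$$V_i=F_i(\Sigma_i),\qquad p_i=F_i(x_i).$$
The sets $V_i$ are continua, and their projections cover $S$ by Lemma~\ref{sep}(i). In particular, $S$ meets at most $Q$ components of $E$.

By \eqref{cap} and \eqref{R}, for every $z\in Z'$ the oscillations of $\Xi^z$ and $w_{\psi_z}\circ\pi$ on each $V_j$ are at most $(C\varepsilon r^{-n}A)^{1/n}$. By \eqref{iso} the same is true on all translates of $V_j$. We fix $\varepsilon=\varepsilon(n,K)$ so that this bound is at most $(c_*A)^{1/n}/300$. Then $Q\le C$.

For $1\le i,j\le Q$ put
$$H_{ij}=\{h\in G:\ V_i\cap h\cdot V_j\ne\emptyset\}.$$
Take the point $z\in Z'$ given by Lemma~\ref{balls} for $y=\pi(p_i)$. Let $\mathcal S_i$ be the set of Lemma~\ref{rank} for the ball $B(z,r)$ and the point $p_i$. If $h,h'\in H_{ij}$, then
$$V_i\cup h\cdot V_j\cup(h-h')\cdot V_i$$
is a continuum containing $p_i$ and $(h-h')\cdot p_i$. On it $\Xi^z$ and $w_{\psi_z}\circ\pi$ oscillate by at most $(c_*A)^{1/n}/100\le\delta$. Thus $h-h'\in\mathcal S_i$, and Lemma~\ref{rank} gives $\dim\spn_\R H_{ij}\le1+2^n\Lambda$. The union $H$ of all the sets $H_{ij}$ therefore spans a space of dimension at most $Q^2(1+2^n\Lambda)$. Let $C_0(n,K)$ be an upper bound for this number. Then (a) holds.

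Suppose that $b>C_0$. There is a nonzero linear functional $\lambda$ on $\R^b$ vanishing on $H$. The set $V=\bigcup_iV_i$ is compact, and $V\cap h\cdot V=\emptyset$ for $h\notin H$. Since the action of $G$ is properly discontinuous, $V$ has an open neighborhood $V'$ with the same property. By \eqref{theta} the function $\lambda\circ\theta$ takes equal values at any two points of $V'$ in the same fiber. It descends to a smooth function on the neighborhood $\pi(V')$ of $S$, with differential $\lambda\circ\eta$. This proves (b).
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}

We use Theorem~\ref{T3} here. Its proof in the next section depends only on Sections~1--3.

\begin{proof}[Proof of Theorem~\ref{T2}]
For closed $N$ the statement is contained in \cite{Pr}, so let $N$ be noncompact. By Poincar\'e duality it suffices to bound $\dim H_c^j(N)$ for $j=1,2$. We may assume that $H^j_c(N)\ne0$. Then $H^{n-j}(N)\ne0$, and Theorem~\ref{core} applies.

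The image of the natural map $H_c^j(N)\to H^j(N)$ consists of classes of finite energy. By Theorem~\ref{T3} its dimension is at most $\binom nj$. We show that the kernel has dimension at most $C_0$.

Suppose the contrary. Then there are $b>C_0$ smooth $(j-1)$-forms $\eta_l$ on $N$ such that the forms $d\eta_l$ have compact supports and are linearly independent in $H_c^j(N)$. Let $X$ be the union of these supports, so that the $\eta_l$ are closed on $E=N\setminus X$.

If $j=1$, the $\eta_l$ are functions, constant on each component of $E$. By Theorem~\ref{core}(a), a nontrivial linear combination $\zeta$ of them vanishes near $\partial W$, for some bounded open set $W\supset X$.

If $j=2$, then by Theorem~\ref{core}(b) a nontrivial linear combination $\zeta_0$ of the $\eta_l$ equals $du$ in a neighborhood of $\partial W$. Take a smooth function $\kappa$ with compact support in this neighborhood and equal to $1$ near $\partial W$. Then $\zeta=\zeta_0-d(\kappa u)$ vanishes near $\partial W$, and $d\zeta=d\zeta_0$.

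In both cases $\chi_W\zeta$ is smooth and has compact support. Since $\supp d\zeta\subset X\subset W$, we have $d(\chi_W\zeta)=d\zeta$. Thus a nontrivial combination of the $d\eta_l$ is zero in $H^j_c(N)$, a contradiction. Hence $b_{n-j}(N)\le C_0+\binom nj$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We have $b_0(N)=1$ and $b_4(N)\le1$, and Theorem~\ref{T2} bounds $b_2(N)$ and $b_3(N)$. Any $n+1$ loops which are independent in real homology generate a subgroup of $\pi_1(N)$ that maps onto $\mathbb Z^{n+1}$. So the growth theorem of Pankka and Rajala quoted in the Introduction gives $b_1(N)\le n=4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
(a) By Alexander duality $\check H^1(X;\R)\cong H_{n-2}(S^n\setminus X;\R)$, and Theorem~\ref{T2} applies.

(b) The degrees $0,1,n-2,n-1,n$ are handled as above. Let $2\le k\le n-3$. We use the exact sequence
$$\check H^{j-1}(X;\R)\to H_c^j(N)\to H^j(M)\to\check H^j(X;\R)$$
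and the vanishing of $\check H^j(X;\R)$ for $j\ge2$. For $j=k$ they show that $H_c^k(N)\to H^k(M)$ is onto. For $j=n-k$ they show that $H_c^{n-k}(N)\to H^{n-k}(M)$ is injective, so the dual map $H^k(M)\to H^k(N)$ is onto. Thus every class in $H^k(N)$ has a compactly supported representative, and $b_k(N)\le\binom nk$ by Theorem~\ref{T3}.
\end{proof}

\begin{remark}\label{sharp}
The constant in \eqref{question} must depend on $K$ in each degree $2\le k\le n-1$. Let $Y$ be the sphere $S^{k+1}$ with $q+1\ge3$ points removed, in a metric with cylindrical ends. By \cite[Theorem~1.2]{DP} there is a mapping $\R^{k+1}\to Y$ of bounded length distortion. With a suitable orientation it is quasiregular, and the singular values of its derivative are bounded above and below almost everywhere \cite{MVa}. Its product with the identity is a quasiregular mapping $\R^n\to Y\times\R^{n-k-1}$, and the target has $b_k=q$. For $n=4$ and $k=2$ the target is simply connected and has one end.
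\end{remark}

\section{Proof of Theorem~\ref{T3}}

The limiting argument below is that of Prywes \cite{Pr}; see also \cite{HP}. The compactness of the target is replaced by Proposition~\ref{norm}(i) and Lemma~\ref{compare}(a). We may again assume that $N$ is noncompact.

Let $\alpha_1,\dots,\alpha_b$, $b\ge1$, be smooth closed $k$-forms in $L^{n/k}(N)$ with linearly independent classes. By Poincar\'e duality there are closed compactly supported $(n-k)$-forms $\beta_j$ with $\int_N\alpha_i\wedge\beta_j=\delta_{ij}$. Choose an admissible domain $D$ containing their supports. Proposition~\ref{norm} gives rescalings $f_l$ of $f$, with measures $\mu_l$, such that $A_l=\mu_l(B_1)\to\infty$ and the counting function of $f_l$ on $B_{10}$ is at most $C_2A_l$. By \eqref{cov} the weakly closed forms
$$\alpha_i^l=A_l^{-k/n}f_l^*\alpha_i,\qquad\beta_j^l=A_l^{-(n-k)/n}f_l^*\beta_j$$
are bounded in $L^{n/k}(B_{10})$ and $L^{n/(n-k)}(B_{10})$, respectively. Passing to a subsequence, we assume that they converge weakly to weakly closed forms $\alpha_i^\infty$ and $\beta_j^\infty$.

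Fix $\varphi\in C_0^\infty(B_{10})$, $\varphi\ge0$. By \cite[Section~4]{IL} there is a compact linear operator $\mathcal T$ from $k$-forms to $(k-1)$-forms of class $L^{n/k}(B_{10})$ such that $d\mathcal T\omega=\omega$ for weakly closed $\omega$. Thus $\mathcal T\alpha_i^l\to\mathcal T\alpha_i^\infty$ in norm, and
\begin{equation}\label{divcurl}
\int\varphi^n\alpha_i^l\wedge\beta_j^l=-\int d(\varphi^n)\wedge\mathcal T\alpha_i^l\wedge\beta_j^l\ \longrightarrow\ \int\varphi^n\alpha_i^\infty\wedge\beta_j^\infty.
\end{equation}

Let $w_l$ be the function $w_\varphi$ formed with $f_l$. Then $\av{w_l}^n=\int\varphi^nd\mu_l=O(A_l)$. Lemmas~\ref{energy} and~\ref{compare}(a) give $\|w_l-\av{w_l}\|_{L^n(D)}=O(1)$, and by H\"older's inequality $\|w_l^n-\av{w_l}^n\|_{L^1(D)}=O(A_l^{1-1/n})$. Therefore
\begin{equation}\label{equi}
\int\varphi^n\alpha_i^l\wedge\beta_j^l=\frac1{A_l}\int_Nw_l^n\,\alpha_i\wedge\beta_j=\frac{\delta_{ij}}{A_l}\int\varphi^nd\mu_l+O(A_l^{-1/n}).
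\end{equation}

Since $\varphi$ is arbitrary, \eqref{divcurl} and \eqref{equi} imply that
$$\alpha_i^\infty\wedge\beta_j^\infty=\delta_{ij}\,\alpha_1^\infty\wedge\beta_1^\infty\quad\text{almost everywhere in }B_{10}.$$
Taking $\varphi=1$ on $B_1$, we get $\int\varphi^n\alpha_1^\infty\wedge\beta_1^\infty\ge1$. So there is a point $x$ at which all these identities hold and $\alpha_1^\infty\wedge\beta_1^\infty\ne0$. The covectors $\alpha_1^\infty(x),\dots,\alpha_b^\infty(x)\in\bigwedge^k\R^n$ are then linearly independent, and $b\le\binom nk$. \qed

\end{document}
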